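\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Slice pretzel knots and the order of their parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the slice--ribbon conjecture for every pretzel knot with an even parameter and for every pretzel knot with no parameter $\pm1$, whatever the number and the order of the strands. More generally, we determine all slice pretzel knots outside two explicit families of mutants of ribbon knots. In particular, Lecuona's conjecture on the order of the parameters holds. The order is detected by a mod $2$ count of flat connections on a definite $4$--orbifold, together with twisted Alexander polynomials.
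\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A knot is \emph{slice} if it bounds a smooth disc in $B^4$, and \emph{ribbon} if the disc can be chosen without local maxima. Fox's slice--ribbon conjecture asserts that the two notions agree. We study it for the pretzel knots $P(p_1,\dots,p_n)$, made of $n\ge1$ columns with $p_i\ne0$ half twists. Such a knot is \emph{even} if one parameter is even and \emph{odd} otherwise. Parameters $\pm1$ will be called \emph{units}.

Lisca proved the conjecture for $2$--bridge knots \cite{Li}, and Greene and Jabuka for odd pretzel knots with three strands \cite{GJ}. Lecuona \cite[Theorem 1.1]{L} treated even pretzel knots without units. She showed that, outside an exceptional family, the parameters of a slice knot can be \emph{reordered} into pairs $q,-q$ followed by a single entry or by $\pm(c,-c-1)$. The exceptional family was reduced by Kim, Lee and Song \cite{KLS} and eliminated in a recent preprint of Saurabh \cite{S}. There are further classifications up to reordering for four or five strands \cite{Lo,Br} and for fibered pretzel knots \cite{LW}.

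Reordering is a mutation, so the double branched cover does not see it, but it does affect sliceness. Herald, Kirk and Livingston showed that $P(3,5,-3,-5,7)$ is not slice \cite{HKL}, and Miller found infinitely many such examples with four strands \cite{Mi}. Lecuona conjectured \cite[Section 2]{L} that a pretzel knot without units, even or odd, is ribbon only if its pairs $q,-q$ can be removed by successive cancellations of \emph{adjacent} entries.

To state our result, consider the following moves on a list of parameters.
\begin{itemize}
\item[(a)] Permute the list cyclically, reverse it, move a unit to any position, or replace an entry $\pm2$ by the two entries $\mp2,\pm1$.
\item[(b)] Delete two adjacent entries $q,-q$.
\end{itemize}
Write $1^{[j]}$ for $j$ entries equal to $1$. We call the following lists, in which $c\geq1$, \emph{basic}:
\begin{gather*}
(c),\qquad (c,-c-1),\qquad (1^{[4]},c,-c-1),\qquad (1,3,c,-c-3),\qquad (1,-3,-6),\\
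(1^{[c\pm2]},c)\ \text{ with $c$ even},\qquad (1,c,-c-4)\ \text{ with $c$ odd},\qquad (1^{[4]},-3,-3,-3).
\end{gather*}
Let $\mathcal F$ be the set of lists of odd integers which, up to order and an overall sign, consist of one or more pairs $q,-q$ together with either $(1,c,-c-4)$, $c\ge3$, or $(1^{[4]},-3,-3,-3)$.

\begin{thm}\label{t:main}
Let $K=P(p_1,\dots,p_n)$ be a pretzel knot whose list of parameters is not in $\mathcal F$. The following are equivalent.
\begin{itemize}
\item[$(1)$] $K$ is slice.
\item[$(2)$] $K$ is ribbon.
\item[$(3)$] The moves \textup{(a)} and \textup{(b)} turn $(p_1,\dots,p_n)$ into a basic list or the negative of one.
\end{itemize}
\end{thm}

\begin{cor}\label{c:main}
The slice--ribbon conjecture holds for all even pretzel knots and for all pretzel knots without units. A pretzel knot without units is slice if and only if successive deletions of cyclically adjacent entries $q,-q$ leave one entry, or two entries with sum $\pm1$. Moreover, every slice pretzel knot has a ribbon mutant.
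\end{cor}

\begin{rem}
We do not prove the slice--ribbon conjecture for the lists in $\mathcal F$. Remark~\ref{r:open} describes what is left open. The preprint \cite{S} is used only to exclude Lecuona's exceptional family, in Theorem~\ref{t:known}.
\end{rem}

The proof has three steps. First, as in \cite{GJ,L}, we combine Donaldson's theorem, the signature and the correction terms. A slice disc then determines a specific matching of parameters in pairs $q,-q$, and we classify the unmatched ones. Second, we show that two matched pairs never alternate in the cyclic order. This is the main point. Anti-self-dual connections on a bundle that admits a flat connection are flat, and counting them forces certain representations to extend over the complement of the disc. Alternating pairs make such extensions impossible. Counting anti-self-dual connections on definite orbifolds goes back to Fintushel and Stern \cite{FS}, Ruberman used flat ones \cite{R}, and our degree argument is modelled on that of Gerstenhaber and Rothaus \cite{GR}. Third, twisted Alexander polynomials \cite{CG,KL} control the position of the unmatched parameters.

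Section~\ref{s:ribbon} provides the ribbon discs and deduces Corollary~\ref{c:main} from Theorem~\ref{t:main}. Section~\ref{s:pre} introduces the lattices and orbifolds. The three steps occupy Sections~\ref{s:lattice}, \ref{s:flat} and \ref{s:rest}, and the Appendix contains a computation of torsion.

\section{Ribbon pretzel knots}\label{s:ribbon}

\begin{prop}\label{p:ribbon}
A pretzel knot satisfying condition $(3)$ of Theorem~\ref{t:main} is ribbon.
\end{prop}

\begin{proof}
The moves (a) are isotopies. Move (b) is a band move that splits off an unknot \cite[Proposition 2.1]{L}. So it preserves the concordance class, and the longer list gives a ribbon knot whenever the shorter one does.

The lists $(c)$ and $(c,-c-1)$ give the unknot. The lists $(1^{[4]},c,-c-1)$, $(1,-3,-6)$, $(1^{[c\pm2]},c)$ and $(1,c,-c-4)$ give, up to mirror image, the $2$--bridge knots with fractions
\[
\frac{(2c+1)^2}{4c+1},\qquad\frac95,\qquad\frac{(c\pm1)^2}{c},\qquad\frac{(c+2)^2}{c+1}.
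\]
These have the form $m^2/(mk\pm1)$ with $m$ odd and $k\in\{1,2\}$, and such knots are ribbon \cite[Theorem 1.2]{Li}. The knots $P(1,3,c,-c-3)$ and $P(1^{[4]},-3,-3,-3)$ do not depend on the order of their parameters, and are ribbon by \cite[Theorem 1.1]{LW}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Every list in $\mathcal F$ is odd, contains a unit, and has a reordering that satisfies $(3)$. This gives the first and last assertions. If a list without units is turned into plus or minus a basic list, that basic list has either no units, or a single unit and an entry $-2$. So it is $(c)$ or $(c,-c-1)$, and the second assertion follows.
\end{proof}

\section{Preliminaries}\label{s:pre}

From now on $K$ is a pretzel knot with a slice disc $D$. Let $V$ be the exterior of $D$, and let $Y=\partial W$ and $W$ be the double covers branched over $K$ and $D$. Then $W$ is a rational homology ball and $H_1(W)$ has odd order. After taking a mirror image, applying (a) and deleting pairs $1,-1$, we assume that $e=\sum1/p_i>0$, that no parameter is $-2$, and that all units have the same sign. Let $j$ be the sum of the units. Denote the other parameters by $-a_1,\dots,-a_s<0$ and $c_1,\dots,c_{s'}>0$.

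\subsection{Double branched covers and lattices}

With a suitable orientation, $Y$ bounds a negative definite plumbing $M$ \cite[Section 3]{L}. Let $\Lambda$ be its intersection lattice with the sign reversed, and $m$ its rank. The central vertex $v_0$ has norm $s'+j$. It is joined to vertices $v_i$ of norm $a_i$, with $v_0\cdot v_i=1$, and to one end of a chain of $c_k-1$ vertices of norm $2$ for each $k$. The $v_i$ and the chains are the \emph{legs}. They span a sublattice $\Lambda_L$. Put $X=M\cup-W$. We use three known slice conditions.
\begin{itemize}
\item[(SC1)] $\Lambda$ has odd index in $H_2(X)/\mathrm{Tors}$, which is the standard lattice $\Z^m$ \cite{D}.
\item[(SC2)] $\Lambda$ meets every cube $x+\{0,1\}^m$, $x\in\Z^m$. This is the correction term obstruction of \cite[Section 3]{GJ}; see also \cite[Section 6]{L}. It is called cubiquity in \cite{GO}.
\item[(SC3)] The unique characteristic vector $w\in\Lambda$ that is a sum of distinct vertices has norm $m$. This expresses $\sigma(K)=0$ \cite[Theorem 5]{Sav}.
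\end{itemize}
The vertices in $w$ form the \emph{Wu set}, and they are pairwise orthogonal. By (SC1) and (SC3) all coordinates of $w$ are $\pm1$. For $v$ in the Wu set, $w\cdot v=v\cdot v$ forces each coordinate of $v$ to be zero or equal to that of $w$. Thus \emph{the Wu vertices have entries $0,\pm1$, and their supports partition the coordinates}.

The chain vertices are independent mod $2$, so their two-element supports are the edges of a forest. Two edges meet exactly when the vertices are adjacent. Hence, up to signs, the $k$-th chain is $e_1-e_2,\dots,e_{c_k-1}-e_{c_k}$ on its own \emph{block} of $c_k$ coordinates. Regard every other coordinate as a block of size $c_k=1$. There are $s+1$ blocks in all.

On the $k$-th block $v_i$ is constant, say equal to $\alpha_{ik}$. The coordinates of $v_0$ on a block with $c_k>1$ are $(x\pm1,x,\dots,x)$. If $y_k$ is the sum of the coordinates of $v_0$ on the $k$-th block, then $y_k\equiv\pm1\pmod{c_k}$ and
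\begin{equation}\label{e:blocks}
\sum_kc_k\alpha_{ik}\alpha_{i'k}=a_i\delta_{ii'},\qquad \sum_k\alpha_{ik}y_k=1,\qquad
j=\sum_{c_k>1}\frac{y_k^2-1}{c_k}+\sum_{c_k=1}y_k^2 .
\end{equation}
In particular $j\geq0$. We may change the sign of a whole block. Let $\Lambda'\subset\Z^{s+1}$ be the image of $\Lambda$ under block sums. It is spanned by $y$ and the vectors $(c_k\alpha_{ik})_k$. By (SC2), the \emph{box} $\prod_k\{0,\dots,c_k\}$ meets every coset of $\Lambda'$.

Suppose that the row $\alpha_i$ is, up to sign, the $k$-th basis vector. Then $a_i=c_k$ is odd, $y_k=\pm1$, and all other rows vanish in column $k$. We call the two parameters $-a_i,c_k$, with their positions in the list, a \emph{matched pair}. The unmatched parameters form the \emph{core}. Projecting away the blocks of the matched pairs shows that the core satisfies (SC1) and (SC2). It satisfies (SC3) because mutation and move (b) preserve the signature.

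\subsection{Two orbifolds}

The manifold $Y$ is Seifert fibered over a sphere with cone points $z_i$ of orders $|p_i|$. The covering involution $\tau$ induces the reflection in an equator through $z_1,\dots,z_n$, in this order \cite{Mo}. Let $C$ be the associated orbifold disc bundle, which is $M$ with its legs collapsed. Set
\[
Z=C\cup-W,\qquad \cO=Z/\tau,\qquad G^0=\pi_1^{\rm orb}(Z)\subset G=\pi_1^{\rm orb}(\cO).
\]
Then $b_1(Z)=b^+(Z)=0$. Since $\tau$ reverses the base sphere, $H^2(\cO;\R)=0$.

Let $x_i\in G$ be the reflection in the arc $z_iz_{i+1}$, with $x_0=x_n$, and put $g_i=x_{i-1}x_i$. In a chart $\C^2$ at $z_i$, $\tau$ is complex conjugation and $g_i$ rotates the two factors by $2\pi/|p_i|$ and $\pm2\pi/|p_i|$. The sign changes with the sign of $p_i$. The group $G$ is a quotient of $\pi_1(V)$, and $x_i$ is the image of the meridian of the upper bridge between columns $i$ and $i+1$. The group $H_1(G^0)$ is a quotient of $H_1(W)$, so it has odd order. As $H_1(G)=\Z/2$, the reflections act on $H_1(G^0)$ by $-1$.

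\begin{lem}\label{l:char}
Let $p_i,p_{i'}$ be a matched pair. Every character $\psi\colon G^0\to U(1)$ satisfies $\psi(g_i)\psi(g_{i'})=1$. For every $\zeta$ with $\zeta^{p_i}=1$ there is a character with $\psi(g_i)=\zeta$ and $\psi(g_l)=1$ for all $l\ne i,i'$.
\end{lem}

\begin{proof}
Let $L\subset X$ be the union of the spheres of the legs, so that $G^0=\pi_1(X\setminus L)$. Consider the exact sequence
\[
H_2(X)\to\Hom(\Lambda_L,\Z)\to H_1(X\setminus L).
\]
The image of the second map is generated by the $g_l$, and its character group is $(\Z^m\cap\Q\Lambda_L)/\Lambda_L$. The block of the pair is rationally spanned by its two legs and is orthogonal to the other legs. So it contributes a direct summand $\Z/|p_i|$, generated by a coordinate vector. This character has order $|p_i|$ and is trivial on the other $g_l$, while the complementary summand is trivial on $g_i$ and $g_{i'}$. Now use $g_1\cdots g_n=1$, and extend characters to $H_1(G^0)$.
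\end{proof}

\section{First obstructions to sliceness: the core}\label{s:lattice}

In this section we replace the list by its core, so no row $\alpha_i$ is plus or minus a basis vector. Let $\mu_c(\nu)$ be the least norm of a vector in $\Z^c$ with coordinate sum $\nu$. It does not increase with $c$, and $|\nu|\le\mu_c(\nu)\le\mu_1(\nu)=\nu^2$. Put $u=v_1+\dots+v_s$ and
\[
h(\nu)=j\nu^2+\sum_{c_k>1}\mu_{c_k}(\nu)-\sum_i\mu_{a_i}(\nu).
\]

\begin{lem}\label{l:short}
Suppose that all blocks have odd size. Let $\pi_k\in\{1,2\}$ have the parity of $\sum_i\alpha_{ik}$.
\begin{itemize}
\item[$(1)$] If $h\ge0$, then $\sum a_i\le\sum_{\pi_k=1}c_k+\sum_{\pi_k=2}(2c_k+2)$.
\item[$(2)$] If $h(\nu)\ge|\nu|$ for all $\nu$, then $1+\sum a_i\le\sum_{\pi_k=1}(c_k+2)+\sum_{\pi_k=2}(2c_k+1)$.
\end{itemize}
\end{lem}

\begin{proof}
A vector in $u+2\nu v_0+2\Lambda_L$ has norm at least $\sum a_i+4h(\nu)$. Indeed, $v_0$ and the chains contribute at least $4j\nu^2+4\sum_{c_k>1}\mu_{c_k}(\nu)$. If $v_i$ has coefficient $-(2l+1)$, it contributes $a_i+4l(l+1)a_i-4(2l+1)\nu$. This is at least $a_i-4\mu_{a_i}(\nu)$, because $z^2\ge(2l+1)z-l(l+1)$ for all $z\in\Z$.

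By (SC2) there are $\nu$ and $u'\in u+2\nu v_0+2\Lambda_L$ with the following properties. If $\pi_k=1$, the coordinates of $u'$ on block $k$ are $\pm1$. If $\pi_k=2$, their sum is $2z_k$ with $-(c_k-1)/2\le z_k\le(c_k+1)/2$. Adding even multiples of chain vertices, we make the norm on a block of the second kind equal to $4|z_k|$. This proves (1).

In the same way, $u'-2v_0$ can be adjusted to a vector $u''$ with norm at most $c_k+8$ on blocks of the first kind and norm $4|z_k-1|$ on the others. Since $3|z_k|+|z_k-1|\le2c_k+1$, the right side of (2) is at least
\[
\tfrac34|u'|^2+\tfrac14|u''|^2\ge\sum a_i+3|\nu|+|\nu-1|\ge1+\sum a_i.\qedhere
\]
\end{proof}

\begin{lem}\label{l:odd}
If $K$ is odd, its core is $(c)$, $(1,c,-c-4)$ or $(1^{[4]},-3,-3,-3)$.
\end{lem}

\begin{proof}
The Wu set consists of $v_0$ and the chain vertices at even distance from it. So we may assume $y_k=1$ for all $k$. The block sizes are then exactly the positive parameters, units included. Every row has sum $1$, so its Euclidean norm $|\alpha_i|^2$ is odd and at least $3$. If $s=0$ the core is $(c)$. Assume $s\ge1$.

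For $r\ge1$, no $r$ rows are supported on $r$ columns. Otherwise they form an orthogonal basis for the form $\sum c_kx_kx'_k$ on these columns. Parseval's identity for the vector $(1/c_k)_k$ then gives $\sum1/c_k=\sum1/a_i$. For the coordinate vectors it gives $1/c_k=\sum_i\alpha_{ik}^2/a_i$. Together these force $|\alpha_i|^2=1$, a contradiction. In particular $N_k=\sum_i\alpha_{ik}^2$ is positive, so $N_k\ge\pi_k$.

The rows are independent, so there is an injection $i\mapsto k(i)$ with $\alpha_{ik(i)}\ne0$. Then $a_i\ge c_{k(i)}$, and hence $h(\nu)\ge|\nu|$. Since $\sum a_i=\sum c_kN_k$, Lemma~\ref{l:short}(2) becomes
\begin{equation}\label{e:odd}
\sum_i(|\alpha_i|^2-3)+\sum_k(c_k-1)(N_k-\pi_k)\le2.
\end{equation}
So all rows have norm $3$, except possibly one of norm $5$.

By orthogonality mod $2$, the supports of two rows of norm $3$ share no column or two columns. Sharing two columns is therefore transitive, and divides these rows into \emph{clusters}. Three rows cannot share the same two columns, since a plane does not contain three orthogonal nonzero vectors. It follows that a cluster is one row on three columns, or two or three rows on four columns. Call the number of columns minus the number of rows its \emph{defect}. The defect is $2$, except for a cluster of three rows. Such a cluster has defect $1$ and supports of the form $123$, $124$, $134$.

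If all rows have norm $3$, the defects add up to $1$. So $s=3$ and $(N_k)=(3,2,2,2)$. Orthogonality makes all $c_k$ equal, and \eqref{e:odd} gives $c_k=1$. The core is $(1^{[4]},-3,-3,-3)$.

Suppose that a row $\beta$ has norm $5$. The defects and the number of columns outside the clusters now add up to $2$. Assume first that $\beta$ has five nonzero entries. Then there are at least five columns, so no cluster has defect $2$. The support of $\beta$ meets every other support evenly, so it contains $0$ or $3$ columns of each cluster. Thus $5$ is a sum of two numbers from $\{0,1,3\}$, which is false. Hence the nonzero entries of $\beta$ are $2,-1$. Such a row is not orthogonal to any row of norm $3$ whose support it meets. Its two columns lie outside the clusters, so there are no clusters and $s=1$. Now \eqref{e:odd} gives $c_1=1$, and the core is $(1,c,-c-4)$.
\end{proof}

\begin{lem}\label{l:even}
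If $K$ is even, its core is a basic list or $(c,-c-2,-a)$, where $c\ge3$ is odd and $a$ is $\frac{(c+1)^2}2$ or $\frac{(c+1)^2}2+4$.
\end{lem}

\begin{proof}
\emph{Case 1: $n$ is even.} The Wu set is $\{v_1,\dots,v_s\}$. These $s$ rows partition $s+1$ columns, and each uses at least two. So $s=1$ and we may take $\alpha_1=(1,1)$. Call the block sizes $c,c'$, ordered so that $y=(r+1,-r)$ with $r\ge0$. If $r=0$, then $c'=1$ and the core is $(c,-c-1)$. If $r=1$, then $c\in\{1,3\}$, and \eqref{e:blocks} gives $(1^{[4]},c',-c'-1)$ or $(1,3,c',-c'-3)$.

Let $r\ge2$. The index of $\Lambda'$ is $(r+1)c'+rc$, and two opposite corners of the box are congruent. Hence $r/c+(r-1)/c'\le1$. The congruences on $y$ now force $c=r+2$ and $c'=r+1$, and the inequality gives $r=2$. The index is then $17$. But the $20$ points of the box contain four disjoint pairs differing by $(3,-2)$, a contradiction.

\smallskip
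\emph{Case 2: $n$ is odd and the even parameter $c$ is positive.} The Wu set consists of all $v_i$ and alternate vertices of the even chain, which cover its block. The $s$ rows partition the other $s$ columns, so $s=0$. The box gives $|y_1|\le c+1$. Thus $|y_1|\in\{1,c-1,c+1\}$ and $j\in\{0,c-2,c+2\}$.

\smallskip
\emph{Case 3: $n$ is odd and the even parameter is $-a<0$.} The Wu set consists of the $s-1$ vertices $v_i$ of odd norm. Each uses an odd number of columns, at least three. So $s=2$, and the rows are $(1,1,1)$ and a row $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ with
\[
\sum c_k\alpha_k=0,\qquad \sum c_k\alpha_k^2=a,\qquad\sum y_k=\sum\alpha_ky_k=1.
\]
Suppose that $y=(1,0,0)$. Then $c_2=c_3=1$ and $\alpha=(1,-\lambda,-\lambda')$ with $\lambda+\lambda'=c_1$. The difference of the last two coordinates identifies $\Z^3/\Lambda'$ with $\Z/(\lambda-\lambda')$, and takes three values on the box. So $|\lambda-\lambda'|\in\{1,3\}$, as in \cite{L}. This gives the two values of $a$ in the statement. For $c_1=1$ it gives $(1,-3,-6)$, since $a\ne2$.

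Suppose now that $y$ is not a basis vector. We may assume that $\alpha_1,\alpha_2$ are odd and $\alpha_3$ is even. Not all $y_k$ are odd, so exactly one is, and some even $y_k$ is nonzero. By \eqref{e:blocks}, $j\ge1$, and $j\ge4$ if all $c_k$ are $1$. Hence $h\ge0$, and Lemma~\ref{l:short}(1) gives $a\le c_1+c_2+4$. Up to exchanging the first two blocks, three possibilities remain.
\begin{itemize}
\item $\alpha=\pm(1,-1,0)$ and $c_1=c_2\ge3$. From $y_1-y_2=\pm1$ we get $c_1=3$ and $y_3\equiv4\pmod6$. The index of $\Lambda'$ is $3|c_3(1-y_3)-6y_3|\ge9c_3+18|y_3|$. As $c_3\le|y_3|+1$, this exceeds $15(c_3+1)$. But the box meets at most $15(c_3+1)$ cosets, because $(3,-3,0)\in\Lambda'$.
\item $\alpha=\pm(1,1,-2)$ and all $c_k$ are $1$. Then $y_3=0$, and the index $3|y_1-y_2|\ge9$ exceeds the size of the box.
\item $\alpha=\pm(1,-1,-2)$, $c_1=c_2+2$ and $c_3=1$. Then $y$ is $(1+l,-3l,2l)$ or $(l,1-3l,2l)$ with $l\ne0$. The index is $|c_2y_1-3c_1y_2+2c_1c_2y_3|\ge6c_1+4c_1c_2$, which exceeds the size $2(c_1+1)(c_2+1)$ of the box.\qedhere
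\end{itemize}
\end{proof}

The two extra families are excluded by \cite[Theorem 1.1]{L} for the larger value of $a$, and by \cite[Corollary 1.2]{S}, which builds on \cite{KLS}, for the smaller one.

\begin{thm}[Lecuona; Kim--Lee--Song; Saurabh]\label{t:known}
Let $c$ and $a$ be as in Lemma~\ref{l:even}. No pretzel knot whose parameters are, in some order, $c,-c-2,-a$ and pairs $q,-q$ with $q\ge3$ is slice.
\end{thm}

Thus the core of a slice pretzel knot is basic.

\section{The order of the matched pairs}\label{s:flat}

\begin{thm}\label{t:cross}
Two matched pairs never alternate in the cyclic order of the parameters.
\end{thm}

Suppose that two pairs alternate. Call their cone points \emph{active} and renumber them $z_1,\dots,z_4$ in cyclic order, so that $p_3=-p_1$ and $p_4=-p_2$. If $K$ is even, let the even cone point lie between $z_4$ and $z_1$. We only consider representations that kill the rotations at the inactive cone points, and we compute modulo these rotations. There remain four reflections $x_1,x_2,x_3,x_4=x_0$, with $g_i=x_{i-1}x_i$. Let $r_i$ be the square root of $g_i$ in the odd order group $\langle g_i\rangle$, and put
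\[
R_i=(r_1\cdots r_{i-1})\,r_i\,(r_1\cdots r_{i-1})^{-1},\qquad\gamma=r_1r_2r_3r_4=R_4R_3R_2R_1.
\]
We have $r_ix_ir_i^{-1}=x_{i-1}$, so $x_0$ inverts each $R_i$ and commutes with $\gamma$. Geometrically, $r_i$ turns the arc of the equator after $z_i$ into the straight continuation of the arc before it. So the mirror of $x_0$, followed once around the equator, has holonomy $\gamma$ and passes through points with stabilizers $\langle R_i\rangle$ in $G^0$.

Let $\Sigma\subset Z$ be the fixed surface of $\tau$. It is the union of $D$ and a band over the equator. If $K$ is odd, the band is a M\"obius band. Then $\Sigma=\R P^2$ and $\gamma^2=1$.

Call a unitary representation $\rho$ of $G$ or $G^0$ \emph{admissible} if it kills the inactive rotations, $\rho(g_{i+2})$ is conjugate to $\rho(g_i)^{-1}$ for $i=1,2$, and, when $K$ is odd, $\rho(\gamma)=1$. These conditions concern conjugacy classes of elements of finite order, so they are open and closed. By Lemma~\ref{l:char}, and because $H_1(G^0)$ has odd order, every character of $G^0$ that kills the inactive rotations is admissible.

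\subsection{Counting flat connections}

We use the standard Fredholm theory of the anti-self-duality equation \cite{DK}, in its orbifold form \cite{FS}. Let $(\cX,\Gamma)$ be $(Z,G^0)$ or $(\cO,G)$, and fix $i\in\{1,2\}$. Let $I\subset\Sigma$ be an arc from $z_i$ to $z_{i+1}$ that follows the equator but avoids the inactive points. Let $H',H''$ be the local groups of $\cX$ at its ends, and $H_0$ the local group along it. Put $H=H'*_{H_0}H''$. For $\varphi\in\Hom(H,U(N))$, let $\cR(\varphi)$ be the set of admissible representations of $\Gamma$ that restrict to $\varphi$.

Consider triples formed by a Hermitian orbifold bundle of rank $N$ on $\cX$ that admits a flat connection, a unitary $L^2_4$ connection $A$, and a unitary frame over the midpoint of $I$. Their isomorphism classes form a Hilbert manifold $\mathcal B$. Parallel transport along $I$ defines a map $\Phi\colon\mathcal B\to\Hom(H,U(N))$. It is a submersion, because representations of finite groups are rigid, and we can vary the frame and the transport along each half of $I$. The Chern--Weil formula gives
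\begin{equation}\label{e:cw}
\|F_A^+\|_{L^2}=\|F_A^-\|_{L^2}.
\end{equation}
So the zeros of the Fredholm section $A\mapsto F_A^+$ are flat, and they form the compact space $\Hom(\Gamma,U(N))$.

\begin{lem}\label{l:index}
On $\Phi^{-1}(\varphi)$, the section $F^+$ has index $0$ at every point of $\cR(\varphi)$.
\end{lem}

\begin{proof}
Let $\g$ be the adjoint representation, and $h^0,h^1,h^+$ the Betti numbers of the anti-self-duality complex with coefficients in $\g$. The index on $\mathcal B$ is $N^2-(h^0-h^1+h^+)$. The dimension of $\Hom(H,U(N))$ at $\varphi$ is $N^2-\dim\g^{H'}-\dim\g^{H''}+\dim\g^{H_0}$. So we must show that
\begin{equation}\label{e:index}
h^0-h^1+h^+=\dim\g^{H'}+\dim\g^{H''}-\dim\g^{H_0}.
\end{equation}
Since $\g$ is flat, Kawasaki's index theorem \cite{Ka} expresses the left side as a linear combination of the traces of the elements of the local groups, with coefficients independent of $\g$. A rotation $g\ne1$ with angles $(\theta,\pm\theta)$, in a local group of order $o$, contributes $\frac1{2o}(1\mp\cot^2\frac\theta2)\tr g$. At the two points of a matched pair the traces agree and the signs are opposite. Together they contribute $\frac1o\sum\tr g$, summed over the nontrivial rotations. The same terms occur on the right side of \eqref{e:index}.

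The difference of the two sides is therefore a fixed linear combination of $\dim\g$ and, for $\cO$, of $\tr x_0$. This also holds when $\g$ is replaced by the trivial representation or by the sign representation of $G/G^0$. In those cases the difference is zero, because $b_1(Z)=b^+(Z)=0$. So it is always zero.
\end{proof}

Define $\deg\varphi\in\Z/2$ as the number of zeros near $\cR(\varphi)$ of a small transverse perturbation of $F^+$ on $\Phi^{-1}(\varphi)$. By the usual cobordism argument it is well defined and constant along paths of $\varphi$. If $\deg\varphi=1$, then $\cR(\varphi)$ is nonempty.

\begin{lem}\label{l:deg}
If $\cX=Z$, then $\deg\varphi=1$ for every $\varphi$. If $\cX=\cO$, then $\deg(\Ind\psi\oplus1)=1$ for every character $\psi$ of the index two subgroup $\langle g_i\rangle*\langle g_{i+1}\rangle$ of $H$.
\end{lem}

\begin{proof}
Suppose that a section of index $0$ is equivariant for an involution, and that its restriction to the fixed set, with values in the invariant subbundle, also has index $0$. Then the two degrees agree. To see this, perturb equivariantly in three steps: make the restriction transverse, make the normal derivative invertible at its finitely many zeros, and achieve transversality away from the fixed set. The zeros that are not fixed come in pairs.

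Let $\cX=Z$. For a character $\psi$, the set $\cR(\psi)$ is nonempty by Lemma~\ref{l:char}. It is a coset in a group of odd order, and its points are transverse zeros since $b_1=b^+=0$. So $\deg\psi=1$. Next, change the frame by $\mathrm{diag}(1,\dots,1,-1)$. This is an involution of $\Phi^{-1}(\varphi\oplus\psi)$ whose fixed points are the direct sums. In an admissible direct sum the character is admissible, and hence so is the other summand. By Lemma~\ref{l:index} the restricted index is $0$, so $\deg(\varphi\oplus\psi)=\deg\varphi\cdot\deg\psi=\deg\varphi$. As $H$ is a free product of cyclic groups, every $\varphi$ can be deformed to a sum of characters. This proves the first claim.

Let $\cX=\cO$. The only character of $G$ that is trivial on $H$ is the trivial one, so the same involution gives $\deg(\Ind\psi\oplus1)=\deg\Ind\psi$. Now tensor with the flat real line bundle of the covering $Z\to\cO$ and change the frame by $\mathrm{diag}(1,-1)$. This is an involution of $\Phi^{-1}(\Ind\psi)$. A fixed connection splits over $Z$ into two line bundles exchanged by $\tau$. So the restricted problem is the rank one problem on $Z$ for $\psi$, which has degree $1$.
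\end{proof}

\subsection{Odd knots}

\begin{proof}[Proof of Theorem~\ref{t:cross} for odd $K$]
Take $\cX=Z$, $i=1$ and $N=3$. Let $\varphi(r_1)$ have three distinct eigenvalues. Let $\varphi(r_2)$ act by some $\zeta\ne1$ on a line $\ell$ and trivially on $\ell^\perp$, where $\ell$ lies in no proper $\varphi(r_1)$--invariant subspace. By Lemma~\ref{l:deg}, $\varphi$ has an admissible extension, which we omit from the notation. In it
\[
r_1r_2r_3r_4=1,\qquad r_1^2r_2^2r_3^2r_4^2=1.
\]
Eliminating $r_4$ shows that $u=r_1r_2$ and $v=r_2r_3$ commute. Moreover $uv=(r_1r_2r_1^{-1})r_4^{-1}$ is a product of two complex reflections with eigenvalue $\zeta$, on the lines $r_1\ell$ and $\ell'$, say. The image of $uv-1$ is $E=r_1\ell+\ell'$. Indeed, if the lines differ, a vector fixed by the product is fixed by both factors. If they agree, use $\zeta^2\ne1$.

So $E$ is $u$--invariant. It contains $u\ell=r_1\ell$, and therefore $\ell$. It is then invariant under $r_2$, and hence under $r_1$. Since $\dim E\le2$, this contradicts the choice of $\ell$.
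\end{proof}

\subsection{Even knots}

Here we use $\Sigma$ to produce a class of positive square. For $\g$--valued $2$--forms write $\eta\cdot\eta'=\int\langle\eta\wedge\eta'\rangle$, so that $\eta\cdot\eta=\|\eta^+\|^2-\|\eta^-\|^2$.

\begin{lem}\label{l:vanish}
Let $U$ be a compact simply connected $4$--manifold with boundary, and $\iota\colon U\to\cO$ an orbifold immersion. For $A\in\cR(\varphi)$, let $\eta_A$ be the push-forward of a closed $\iota^*\g$--valued $2$--form supported in the interior of $U$. If $\eta_A$ depends continuously on $A$ and $\eta_A\cdot\eta_A>0$ for all $A$, then $\deg\varphi=0$.
\end{lem}

\begin{proof}
Choose a smooth family $\eta'_A$ near $\cR(\varphi)$ such that $\|\eta'_A-\eta_A\|^2<\eta_A\cdot\eta_A$ on $\cR(\varphi)$. If $\deg\varphi=1$, there are solutions of $F^+_{A_k}=\varepsilon_k(\eta'_{A_k})^+$ with $\varepsilon_k\to0^+$ and $A_k\to A\in\cR(\varphi)$. By \eqref{e:cw}, a subsequence of $F_{A_k}/\varepsilon_k$ has a weak $L^2$ limit $f$, with $f^+=(\eta'_A)^+$ and $f\cdot f\ge0$.

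The connection $\iota^*A$ is trivial. Put $\iota^*A_k=d+b_k$ in Coulomb gauge with the Neumann boundary condition, so that $b_k\to0$ in $L^2_1$. As $H^1(U;\R)=0$, we have
\[
\|b_k\|_{L^2_1}\le C\|db_k\|_{L^2}\le C'\big(\varepsilon_k+\|b_k\|^2_{L^2_1}\big).
\]
Thus $b_k/\varepsilon_k$ is bounded in $L^2_1$, and $\iota^*f$ is exact. It follows that $f\cdot\eta_A=0$, and we reach the contradiction
\[
\eta_A\cdot\eta_A\le(f-\eta_A)\cdot(f-\eta_A)\le\|(f-\eta_A)^+\|^2\le\|\eta_A'-\eta_A\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cross} for even $K$]
Take $\cX=\cO$ and $N=3$. Since $p_3=-p_1$, we can choose $i\in\{1,2\}$ with $p_i\ne p_{i+1}$. Let $\varphi$ represent each of the dihedral groups $H',H''$ faithfully on a plane in $\R^3$ and trivially on its normal line. Choose the planes perpendicular, meeting in the $(-1)$--eigenline of $x_i$. Rotating one plane onto the other deforms $\varphi$ to some $\Ind\psi\oplus1$. So $\deg\varphi=1$.

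The band in $\Sigma$ is cut at the even cone point, where each of its ends is folded by the rotation $-1$. Thus $\Sigma$ is the image of a sphere with two cone points of order $2$, both mapped to the even cone point. Its double cover is an immersed sphere in $\cO$. Let $U$ be the normal disc bundle. Fix $\rho\in\cR(\varphi)$, again omitted from the notation. For $y\in\g=\mathfrak u(3)$, let $\eta(y)$ be the push-forward of the Thom form times the parallel section $y$. We claim that, for $y,y'$ commuting with $x_0$,
\begin{equation}\label{e:lambda}
\eta(y)\cdot\eta(y')=\kappa\langle y,\lambda y'\rangle,\qquad
\lambda=\sum_{l=1}^4p_lP_l+\beta\,(2-\Ad\gamma-\Ad\gamma^{-1}).
\end{equation}
Here $P_l$ is the average over $\langle\Ad R_l\rangle$, and $\kappa\ne0$ and $\beta$ are constants.

To see this, add up the local intersections. In the chart at an active point $z_l$, the plane $\R^2$ meets each of its $|p_l|-1$ rotated copies once. The sign is the same for all the copies, and it changes with the sign of $p_l$. This contributes $p_lP_l-\operatorname{sign}p_l$. The normal Euler number and the inactive points contribute scalars, except that the intersections between the two ends of the band contribute a multiple of $\Ad\gamma+\Ad\gamma^{-1}$. With trivial coefficients the total is zero, since $H^2(\cO;\R)=0$. As $\sum p_l=0$, this determines the scalar and proves \eqref{e:lambda}.

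Let $\xi_0$ be a unit $(-1)$--eigenvector of $x_0$. Each $R_l$ is nontrivial, has odd order and is inverted by $x_0$. So it is a rotation by some angle $\theta_l$ in the plane spanned by $\xi_0$ and a unit vector $\xi_l\perp\xi_0$. Admissibility gives $\theta_{l+2}=\pm\theta_l$. Put $y_0=\sqrt{-1}\,x_0$. Averaging $x_0$ over $\langle R_l\rangle$ gives $1-\xi_0\xi_0^*-\xi_l\xi_l^*$, and $\gamma$ commutes with $x_0$. Hence
\[
\lambda y_0=-\sqrt{-1}\sum_l p_l\,\xi_l\xi_l^*,\qquad\langle y_0,\lambda y_0\rangle=0.
\]

We show that $\lambda y_0\ne0$. By the choice of $\varphi$, $\xi_i\perp\xi_{i+1}$. If $\lambda y_0=0$, then, with indices in $\{1,\dots,4\}$ read cyclically,
\[
p_i\xi_i\xi_i^*+p_{i+1}\xi_{i+1}\xi_{i+1}^*=p_i\xi_{i+2}\xi_{i+2}^*+p_{i+1}\xi_{i+3}\xi_{i+3}^*.
\]
Determinants on $\xi_0^\perp$ give $\xi_{i+2}\perp\xi_{i+3}$. Since $p_i\ne p_{i+1}$, comparing eigenlines gives $\C\xi_3=\C\xi_1\perp\C\xi_2=\C\xi_4$. Now $\gamma$ preserves $\C\xi_0$, so the unit vectors $R_2R_1\xi_0$ and $R_3^{-1}R_4^{-1}\xi_0$ are proportional. But their components along $\xi_1$ have the different moduli $|\sin\theta_1|$ and $|\sin\theta_1\cos\theta_2|$.

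So $\lambda y_0\ne0$ on the compact set $\cR(\varphi)$. For small $\varepsilon>0$, the element $y=y_0+\varepsilon\kappa\lambda y_0$ commutes with $x_0$ and satisfies
\[
\eta(y)\cdot\eta(y)=2\varepsilon\kappa^2|\lambda y_0|^2+O(\varepsilon^2)>0
\]
throughout $\cR(\varphi)$. Lemma~\ref{l:vanish} gives $\deg\varphi=0$, a contradiction.
\end{proof}

\section{Remaining cases}\label{s:rest}

A matched pair cuts the cyclic list into two sides. We say that it \emph{separates the core} if each side contains a parameter of the core that is not a unit.

\subsection{Twisted Alexander polynomials and separating pairs}

\begin{prop}\label{p:sep}
If $K$ is even and a matched pair $a,-a$ separates the core, then the core is $(1,1,3,-4)$ and $|a|=3$.
\end{prop}

Let $k$ be the even parameter, and let $B$ consist of the non-unit core parameters on the other side of the pair. Put $t=-\exp(2i\phi)$ and $\omega=\tan^2\phi$. Define rational functions of $t$ by $f_p=\tan\phi\cot p\phi$, except that $f_k=1/(k\cos^2\phi)$ when $n$ is odd. Write $f^*(t)=f(-t)$. Then $f_p^*=1/f_p$ for odd $p$, and $f_k^*=-f_k/\omega$ when $n$ is even. Set
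\[
f=\sum_{p\in\rm core}f_p,\qquad\delta=\sum_{q\in B}(f_q-1/f_q),\qquad\Xi=(1-\delta/f)(1+\delta/f^*).
\]
Let $d>1$ be a prime power dividing $a$, let $\zeta$ be a primitive $d$-th root of unity, and put $S=(2-\zeta-\bar\zeta)/4$. The next lemma is proved in the Appendix.

\begin{lem}\label{l:norm}
We have $1-S+S\,\Xi=g(t)g(t^{-1})$ for some $g\in\F(t)$, where $\F\subset\R$ is an extension of $\Q(\zeta+\bar\zeta)$ of odd degree.
\end{lem}

In particular $1-S+S\,\Xi\geq0$ for real $\phi$, and we may choose $\zeta$ so that $S=\cos^2(\pi/2d)$. Also, at $\phi=0$ we have $f=e$ and $f^*=\infty$. This gives two tests:
\begin{gather}
\Xi\ge-\tan^2(\pi/2d)\ge-1/3\quad\text{for real }\phi,\label{e:T1}\\
1+\frac Se\sum_{q\in B}\Big(q-\frac1q\Big)\quad\text{is a square in }\Q(\zeta+\bar\zeta).\label{e:T2}
\end{gather}

\begin{proof}[Proof of Proposition~\ref{p:sep}]
First suppose that
\begin{equation}\label{e:mod8}
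k\equiv2\pmod4,\qquad B=\{q\},\qquad q\equiv\pm3\pmod8 .
\end{equation}
Take $d$ prime. The number in \eqref{e:T2} is $1+4\kappa(2-\zeta-\bar\zeta)$, where $\kappa\in\Q$ is a $2$--adic unit. The trace of $2-\zeta-\bar\zeta$ is $d$. So the norm to $\Q$ is $5$ mod $8$, and is not a square. Thus \eqref{e:mod8} is impossible, which excludes the core $(1,-3,-6)$.

Three families of basic even lists with at least two non-units remain, all with $n$ even. For them we use the addition formula
\[
f_k=\frac{\omega-f_qf_l}{f_q+f_l}\qquad\text{when }k+q+l=0.
\]

\emph{The core $(k,q)$, with $k+q=-1$.} Here $B=\{q\}$. At $\phi=\pi(|q|-1)/2|q|$ the function $f_q$ has a pole, and $\Xi=-\omega\le-3$. This contradicts \eqref{e:T1}.

\smallskip
\emph{The core $(1^{[4]},k,q)$, with $k+q=-1$.} Again $B=\{q\}$, and $q\ne-3$ by \eqref{e:mod8}. Where $f_q=-3$ we find $\Xi=3(3\omega-13)/(25\omega+9)$, which is less than $-1/3$ for $\omega\le2$. For $q=3$ we have $f_q=-3$ at $\omega=5/3$. For $|q|\ge5$ the function $f_q$ takes the value $-3$ somewhere in $0<\phi<3\pi/2|q|$, and there $\omega<2$.

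\smallskip
\emph{The core $(1,3,k,q)$, with $k+q=-3$ and $q\ge1$ or $q\le-5$.} Note that $f_3=(1-3\omega)/(3-\omega)$.

If $3\in B$ and $|q+1|\ge6$, take $\phi=\pi/|q+1|$. Then $f_q=-1$ and $\Xi=1-16\cos^22\phi\le-3$.

If $B=\{q\}$ and $|q|\ge7$, then $f_q$ has a pole with $2\pi/9\le\phi\le3\pi/10$, so with $0.7<\omega<2$. At this pole $1/\Xi=1+1/f_3+f_3/\omega$. For $\omega\le1$ the last two terms lie in $[-2.1,-1]$ and $[-1,0)$. For $\omega\ge1$ they lie in $[-1,0)$ and $[-2.5,-1]$. So $-3<1/\Xi<0$, contradicting \eqref{e:T1}.

The cases $(q,B)=(3,\{3\})$, $(-5,\{3\})$ and $(-5,\{-5\})$ fall under \eqref{e:mod8}. Four cases are left.
\[
\begin{array}{c|c|c|c|c|c|c}
q&B&\omega&f_3&f_q&f_k&\Xi\\\hline
5&\{5\}&1/7&1/5&-1/11&31/21&-1387/1493\\
-5&\{3,-5\}&1/7&1/5&1/11&3/7&-2867/2317\\
3&\{3,3\}&1/5&1/7&1/7&22/35&-7111/5561\\
1&\{3\}&13/7&-4&1&-41/21&-629/36271
\end{array}
\]
The first three contradict \eqref{e:T1}. In the last the core is $(1,1,3,-4)$. Since $629/36271>\tan^2(\pi/26)$, \eqref{e:T1} gives $d\le11$. By \eqref{e:T2}, $41-8(\zeta+\bar\zeta)$ is a square. For $d=5,7,9,11$ its norm is $1945$, $76609$, $61561$, $118773073$ respectively, and none of these is a square. So $3$ is the only prime power dividing $a$.
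\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:ribbon} it remains to show that (1) implies (3). The moves preserve sliceness, and they do not turn a list outside $\mathcal F$ into one in $\mathcal F$. So we may assume that, when the units are ignored, no two cyclically adjacent parameters are opposite. Normalize the list as in Section~\ref{s:pre}. By Section~\ref{s:lattice} the core is basic. It has at most three non-units, so all its orderings are related by (a). It suffices to show that there is no matched pair.

Every matched pair separates the core. Otherwise, by Theorem~\ref{t:cross}, the non-units on one of its sides are matched among themselves without alternation. An innermost pair, possibly the given one, would then be adjacent.

Suppose that a matched pair exists. If $K$ is odd, the core has at least two non-units, so the list is in $\mathcal F$ by Lemma~\ref{l:odd}. This was excluded. If $K$ is even, Proposition~\ref{p:sep} shows that the non-units are $-4$ followed by a string of entries $\pm3$ in which both signs occur. Two adjacent entries are then opposite, a contradiction.
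\end{proof}

\begin{rem}\label{r:open}
For a slice knot with list in $\mathcal F$, the proof still shows that the matched pairs left after all cancellations do not alternate and all separate the core. In the first family this leaves only the knots $P(1,c,q_1,\dots,q_r,-c-4,-q_r,\dots,-q_1)$ and their mirror images. Proposition~\ref{p:sep} uses the even parameter, and we have no substitute for it here.
\end{rem}

\appendix
\section{}

We prove Lemma~\ref{l:norm}. By Lemma~\ref{l:char} there is a character of $G^0$ with values $\zeta^{\pm1}$ on the given pair and $1$ on the other $g_l$. Passing to a primary component, we may assume that its order $d'$ is a power of the prime dividing $d$. The induced representation of $G$ is dihedral, and is defined over $\F=\Q(\cos2\pi/d')$. Pull it back to $\pi_1(V)$ and tensor it with the abelianization $t$, to obtain $\rho$. The meridians $x_i$ are sent to $tJ$ on the side of the even parameter and to $tJ'$ on the other side. Here $J,J'$ are reflections and $JJ'$ has eigenvalues $\zeta^{\pm1}$. Let $\rho_0$ be the abelian representation sending all meridians to $tJ$.

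Both representations are acyclic on $V$ over $\F(t)$. This is \cite[Lemma 4]{CG}: a regular cover of prime power degree of the infinite cyclic cover has finite dimensional rational homology. Both are self-dual under $t\mapsto t^{-1}$. By duality for torsion \cite{Mil,KL}, the torsion of $\partial V$ for each of them has the form $\pm t^rg(t)g(t^{-1})$. The same is then true of the ratio of their torsions on the knot exterior, since the surgery solid torus contributes equally to both.

In a column with $p$ half twists, let $\alpha=x_{i-1}^{\pm1}$ and $\beta=x_i^{\pm1}$ be the meridians of the two upper ends, oriented downwards. Put $\sigma=\alpha\beta$. The lower left meridian is $w=\sigma^l\alpha\sigma^{-l}$ if $p=2l$, and $w=\sigma^l\beta\sigma^{-l}$ if $p=2l-1$. The Wirtinger presentation reduces to the generators $x_1,\dots,x_n,z$, with one relation $z=w^{-1}\alpha$ for each column. Both representations kill $z$. Let $E_i$ be the image of the Fox derivative $\partial(w^{-1}\alpha)/\partial\beta$ times $\beta-1$. Multiply the column of $x_i$ in the Fox matrix by $x_i-1$. The $i$-th row then has entries $-E_i,E_i,-1$ in the columns of $x_{i-1},x_i,z$. So, up to $\pm t^r$, the torsion of the knot exterior is
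\begin{equation}\label{e:wada}
\det\Big(\sum_iE_i^{-1}\Big)\prod_i\frac{\det E_i}{\det(x_i-1)} .
\end{equation}

The two strands of a column are oriented in parallel, except in the even column when $n$ is odd. In a parallel column put $\Delta=\sigma^l$ for $p=2l$ and $\Delta=-\alpha^{-1}\sigma^l$ for $p=2l-1$. Outside the pair we have $\alpha=\beta$ and $\Delta=(-\alpha)^p$. In the two columns of the pair $\Delta=-t^{\pm p}J''$, where $J''$ is the unique reflection in $\langle J,J'\rangle$ that exchanges $J$ and $J'$. Using $w=\alpha$ and $\Delta\alpha=\beta\Delta$, Fox calculus gives
\[
E_i=(\alpha^{-1}-1)(\sigma-1)^{-1}\alpha(\beta-1)(1-\Delta).
\]
With $h(x)=(1+x)(1-x)^{-1}$ this is equivalent to
\[
4E_i^{-1}=\big(h(\alpha)+h(\beta)\big)+h(\Delta)\big(h(\alpha)+h(\beta)\big).
\]
In the antiparallel column, $h(\alpha)+h(\beta)=0$ and $E_i=l(1-\alpha)(1-\alpha^{-1})$, so $4E_i^{-1}=2f_k(x_i)$.

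Now sum over the columns. The terms $h(\alpha)+h(\beta)$ cancel, because $h(x^{-1})=-h(x)$ and the $\alpha$ of each column is inverse to the $\beta$ of the previous one. Outside the pair the remaining term is $2f_p(x_i)$. In the pair it is $h(-t^pJ'')(h(tJ)+h(tJ'))$, which is odd in $p$, so these two terms cancel. By Theorem~\ref{t:cross} every other matched pair lies on one side, so its terms cancel as well. The units contribute scalars. Writing $f_B=\sum_{q\in B}f_q$, we obtain
\[
2\sum_iE_i^{-1}=(f-f_B)(tJ)+f_B(tJ').
\]
The squared sine of the angle between the axes of $J$ and $J'$ is $S$. So the determinant of this matrix is
\[
ff^*+S\delta(f-f^*-\delta)=ff^*(1-S+S\,\Xi).
\]
For $\rho_0$ it is $ff^*$.

The factors of the product in \eqref{e:wada} are the same for $\rho$ and $\rho_0$, except in the two columns of the pair. For either representation, those two factors are equal and symmetric under $t\mapsto t^{-1}$, up to $\pm t^r$. Hence $1-S+S\,\Xi=\pm t^rg(t)g(t^{-1})$ for some $g\in\F(t)$, and $r=0$ by symmetry.

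Finally we fix the sign. At $t=\sqrt{-1}$ we have $\delta=0$. By the rank one case of \eqref{e:wada}, a zero of $ff^*$ at this point would make $\pm\sqrt{-1}$ a root of the Alexander polynomial of $K$, which is impossible. So $\Xi=1$ there, and the sign is positive. \qed

\end{document}
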